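# Blind super-resolution and off-grid compressed sensing need no minimum separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the minimum-separation hypothesis from three basic problems about sums of $J$ complex exponentials.

1. One explicit semidefinite program recovers every such sum exactly from $J\operatorname{polylog}N$ uniformly random samples out of $N$. If each exponential is modulated by an unknown waveform from a known random $K$-dimensional subspace, the same program succeeds once $N\gtrsim JK\operatorname{polylog}N$.
2. In Gaussian noise, the modulated signal can be estimated with squared error $\sigma^2JK\operatorname{polylog}N$. This is the oracle rate up to logarithms.
3. Without modulation, one convex estimator attains the minimax rate $\sigma^2J\log(eN/J)$ up to an absolute constant, for all $J$ at once and over all linear recurrences of order $J$.

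The main new tool is a fixed weight under which every space of exponentials with real frequencies is incoherent.

## 1. Introduction

### 1.1 The model

Let $N=4M+1$ and $T=\{-2M,\dots,2M\}$. Let $\mathcal S_J$ be the set of sequences

$$X_t=\sum_{j=1}^J h_je^{i\theta_jt}\quad(t\in T),\qquad h_j\in\mathbb C^K,\ \theta_j\in\mathbb R .$$

Nothing is assumed about the $h_j$ or the $\theta_j$. We observe

$$y=\mathcal BX+z,\qquad (\mathcal BX)_t=b_t^*X_t ,$$

where $z$ is noise and the known vectors $b_t\in\mathbb C^K$ satisfy:

**(A)** The $b_t$ are independent, $\mathbb E\,b_tb_t^*=I_K$, and $|b_t|^2\le\kappa$ almost surely.

Taking traces gives $\kappa\ge K$. The model contains three standard problems.

- **Non-stationary blind super-resolution** [1–3]. The $j$th exponential is modulated by the unknown waveform $(b_t^*h_j)_t$. Here $\kappa=\mu K$, where $\mu$ is the coherence parameter of [1].
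- **Compressed sensing off the grid** [4]. Take $K=1$ and $b_t=\sqrt{N/m}\,\xi_t$ with $\xi_t\sim\mathrm{Bernoulli}(m/N)$. About $m$ uniformly random samples are seen, and $\kappa=N/m$.
- **Line spectral denoising** [11]. Take $K=1$ and $b_t=1$.

Throughout, $C,c>0$ are absolute constants, $0<\delta\le1/2$, and $L=\log(N/\delta)$. We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms, and $s_1\ge s_2\ge\cdots$ for singular values.

### 1.2 Best previous results

**Blind super-resolution.** Yang, Tang and Wakin [2] prove exact recovery for $N\gtrsim\mu JK\log^3N$, assuming separated frequencies and random $h_j$. Chen, Gao, Mao and Wei [3] allow deterministic $h_j$ when $N\gtrsim\mu\mu_1JK\log^4N$. Their Vandermonde conditioning parameter $\mu_1$ tends to infinity as two frequencies merge.

With noise, Li, Wakin and Tang [1] obtain squared error $O(\sigma^2\mu^2J^2K\log^2N)$, assuming separation and $N\gtrsim\mu J^2K\log N$. They leave a bound linear in $J$ as an open problem.

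**Off-grid compressed sensing.** Tang, Bhaskar, Shah and Recht [4] use $J\operatorname{polylog}N$ uniform samples, assuming separation and random phases. Poon, Keriven and Peyré [5] dispense with random phases but keep separation. Chen and Chi [6] need $m\gtrsim\mu_1J\log^4N$.

Without separation, near-linear bounds are known for dense Gaussian measurements [7, 8]; see also [9]. Cai, Chen, Shao and Wang [10] recently achieved near-linear sample size and running time for approximate interpolation. Their algorithm chooses its own sample times, and its squared error includes a term $\epsilon\|x\|^2$. To my knowledge, no efficient method was known to recover arbitrary frequencies exactly from a near-linear number of uniform samples.

**Line spectral denoising.** Tang, Bhaskar and Recht [11] obtain $O(\sigma^2J\log N)$ under separation. Nemirovski asked for the minimax risk over all solutions of unknown linear recurrences of order $J$, and for a tractable estimator. The best previous answer is that of Ostrovskii [12]:

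$$O\big(\sigma^2\,(J\log(eN)+\log(1/\delta))\,\log^2(eJ)\,\log(eN/J)\big).$$

### 1.3 New results

Put $n=2M+1$, assume $n\ge61$, and define $\ell$ by $\ell\log\ell=n$. Then $\ell\ge e^3$ and $n/\log n\le\ell\le M$. Define

$$\varphi(s)=\ell\int_0^s\big(\operatorname{arsinh}(\ell u)-\operatorname{arsinh}u\big)\,du,\qquad A_t=\int_{\mathbb R}e^{-2ts-\varphi(s)}\,ds,$$

and set $w_t=A_0/A_t$ for $|t|\le M$. For $x\in\mathbb C^T$ let

$$H(x)=\big(\sqrt{w_pw_q}\;x_{p+q}\big)_{|p|,|q|\le M}.$$

Fix a multiset $\mathcal G$ of $O(K^2)$ vectors in $\{\pm1\}^K$ such that a uniformly chosen $g\in\mathcal G$ has four-wise independent unbiased coordinates [16]. For $X=(X_t)_{t\in T}$ with $X_t\in\mathbb C^K$, define

$$\|X\|_H=\mathbb E_g\,\|H(g^\top X)\|_* .$$

This is the nuclear norm of a block-diagonal matrix of order $n|\mathcal G|$. It does not depend on $J$.

**Theorem A (recovery).** *There is an absolute constant $C_0$ with the following property. Assume (A) and*

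$$N\ge C_0\,\kappa J L^7 .$$

*Then, with probability at least $1-\delta$, the following hold simultaneously for all $X\in\mathcal S_J$.*

1. *$X$ is the unique minimizer of $\|X'\|_H$ subject to $\mathcal BX'=\mathcal BX$.*
2. *If $\|y-\mathcal BX\|_2\le\eta$, every minimizer $\hat X$ of $\|X'\|_H$ subject to $\|y-\mathcal BX'\|_2\le\eta$ satisfies*
$$\sum_{|t|\le\ell/2}|\hat X_t-X_t|^2\le C\eta^2\log^2N.$$

Thus $N\ge C_0\mu JKL^7$ suffices for blind super-resolution, and $m\ge C_0JL^7$ uniform samples suffice for off-grid compressed sensing. In the noiseless case, Prony's method then extracts the frequencies and amplitudes from $X$.

**Theorem B (blind denoising).** *Assume (A), and let the $z_t$ be i.i.d. $\mathcal{CN}(0,\sigma^2)$, independent of $(b_t)$. For all $N,J,K$ there is an estimator $\hat x$ such that, with probability at least $1-\delta$, for all $X\in\mathcal S_J$,*

$$\|\hat x-\mathcal BX\|_2^2\le C\sigma^2\kappa JL^7 .$$

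*The estimator uses $J,\kappa,\sigma,\delta$ and solves $O(L^2)$ semidefinite programs of polynomial size. For all $t$ outside two end segments of length $C\kappa JL^7$, it also returns vectors $\hat X_t$ with $\sum_t|\hat X_t-X_t|^2\le C\sigma^2\kappa JL^6$.*

On the event of Theorem A, $\mathcal B$ is injective on the $JK$-dimensional space obtained by fixing $J$ distinct frequencies. Even an oracle that knows the frequencies therefore has minimax mean squared error $\sigma^2JK$. So Theorem B is optimal up to the factor $\mu L^7$.

For $1\le J\le N$, let $\mathcal X_J$ be the set of $x=(x_0,\dots,x_{N-1})$ for which some nonzero $\alpha\in\mathbb C^{J+1}$ satisfies

$$\sum_{k=0}^J\alpha_kx_{t+k}=0\qquad(0\le t<N-J).$$

This class contains all sums of $J$ exponentials, damped or undamped, and their confluent limits.

**Theorem C (sharp minimax rate).** *Let $N\ge1$ be arbitrary, and let $y=x^\star+z$ with $x^\star\in\mathbb C^N$ and $z_t$ i.i.d. $\mathcal{CN}(0,\sigma^2)$. One semidefinite program, depending only on $N$ and $\sigma$, returns $\hat x$ such that, with probability at least $1-\delta$,*

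$$\|\hat x-x^\star\|_2^2\le\min_{1\le J\le N}\Big[\operatorname{dist}(x^\star,\mathcal X_J)^2+C\sigma^2J\log\frac{eN}J\Big]+C\sigma^2\log\frac1\delta .$$

The class $\mathcal X_J$ contains all signals with $J$-sparse discrete Fourier transform. For these, $\sigma^2(J\log(eN/J)+\log(1/\delta))$ is the known minimax order (see [12, §1]). Theorem C therefore answers both of Nemirovski's questions up to an absolute constant.

Theorems A and B rest on the following inequality.

**Theorem D (universal incoherence).** *For every $J$ and every $x_t=\sum_{j=1}^Jc_je^{i\theta_jt}$ with real $\theta_j$,*

$$\max_{|t|\le M}w_t|x_t|^2\le\frac{480J}{\ell}\sum_{|t|\le M}w_t|x_t|^2 .$$

The constant is at most $480J\log n/n$. For $J\le n$, no positive weight can beat $J/n$, because the diagonal of a rank-$J$ projection sums to $J$. Without a weight, clustered frequencies force a constant of order at least $\min(1,J^2/n)$ at the endpoints. See [13] for unweighted inequalities of this kind and [14] for weighted polynomial ones.

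**Scope.** The exponent 7 is not optimized, and for separated frequencies the earlier bounds have fewer logarithms. Theorem B concerns a new estimator, not the atomic-norm estimator of [1]. The weights are very small near $\pm M$, and no claim is made about floating-point performance. With noise, the guarantees concern the signal, since arbitrarily close frequencies cannot be individually located in a stable way [15].

## 2. Proof of Theorem D

**Lemma 1.** *For integer $t$, $A_t$ is finite exactly when $|t|\le M$. The sequence $(w_t)$ is log-concave, $0<w_t\le1$, and $w_t\ge c$ for $|t|\le\ell$. Moreover $\varphi''>0$, and*

$$\varphi''(s)\ge\frac{\ell}{3r}\qquad\text{whenever }\ \frac1\ell\le r\le\frac1{10}\ \text{ and }\ |s|\le2r. \tag{1}$$

*Proof.* We have

$$\varphi''(s)=\ell\big[(\ell^{-2}+s^2)^{-1/2}-(1+s^2)^{-1/2}\big]>0.$$

In the range of (1) this is at least $\ell\,(1/(\sqrt5\,r)-1)\ge\ell/(3r)$.

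The function $\varphi$ is even, and $\varphi'(s)$ increases to $\ell\log\ell=2M+1$ as $s\to\infty$. This gives the finiteness claim. Hölder's inequality shows that $A_t$ is log-convex. Also $A_t=\int\cosh(2ts)e^{-\varphi(s)}ds\ge A_0$.

Finally,

$$\varphi(s/\ell)=\int_0^{|s|}\big(\operatorname{arsinh}u-\operatorname{arsinh}(u/\ell)\big)\,du.$$

The integrand increases with $\ell$, and for $\ell=e^3$ it tends to 3 as $u\to\infty$. Hence $\frac52|s|-C\le\varphi(s/\ell)\le s^2/2$. It follows that $A_0\ge c/\ell$, and that $A_t\le C/\ell$ for $|t|\le\ell$. ∎

We use Hörmander's estimate in one variable [17, Theorem 2.2.1′]. Let $\psi$ be subharmonic on a plane domain, with $\Delta\psi\ge a$ in distributions for a positive continuous function $a$. Let $f$ be locally square-integrable. If the right side below is finite, there is $u$ with $\bar\partial u=f$ and

$$\int|u|^2e^{-\psi}\le4\int\frac{|f|^2}{a}\,e^{-\psi}. \tag{2}$$

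The same statement holds on the cylinder $\mathbb C/2\pi\mathbb Z$ with coordinate $\zeta=\theta+is$. To see this, substitute $\omega=e^{i\zeta}$ and add the harmonic function $\log|\omega|^2$ to the weight.

Fix $|t_0|\le M$. We will construct a holomorphic function of small norm on the cylinder that agrees with $e^{it_0\zeta}$ at each $\theta_j$. Forcing interpolation by singular weights is a known device; compare [18]. Here the radii of the singular weights adapt to the clustering of the points.

We may assume that the $\theta_j$ are distinct modulo $2\pi$. We may also assume $480J\le\ell$, since otherwise the theorem is trivial.

**Step 1: adaptive discs.** Let $k(\theta,R)$ be the number of frequencies at circular distance at most $R$ from $\theta$. Put

$$r_j=\max\{r>0:\ k(\theta_j,2r)\ge\ell r/48\}.$$

The maximum exists because $k$ is nondecreasing in $R$. We have

$$\frac{48}{\ell}\le r_j\le\frac{48J}\ell\le\frac1{10},\qquad k(\theta_j,2R)\le\frac{\ell R}{48}\quad\text{for all }R\ge r_j. \tag{3}$$

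Let $I$ be the union of the arcs $[\theta_j-2r_j,\theta_j+2r_j]$. A minimal subcover covers each point at most twice. Each arc has length $4r_j\le192\,k(\theta_j,2r_j)/\ell$. Therefore

$$|I|\le384J/\ell. \tag{4}$$

Let $U_j$ be the open disc in the cylinder with centre $\theta_j$ and radius $r_j$. We claim that

$$\sum_j\frac4{r_j^2}\mathbf 1_{U_j}(\theta+is)\le\frac12\varphi''(s). \tag{5}$$

Suppose $\zeta=\theta+is$ lies in some disc. Let $U_{j_0}$ be the smallest such disc, with radius $r$. If $\zeta\in U_j$ and $r_j\le R$, then $\theta_j$ is within $r+R\le2R$ of $\theta_{j_0}$. By (3), there are at most $\ell R/48$ such indices $j$. Thus

$$\sum_{j:\,\zeta\in U_j}r_j^{-2}\le\int_r^\infty\frac2{R^3}\cdot\frac{\ell R}{48}\,dR=\frac{\ell}{24r}.$$

Since $|s|\le r$, inequality (1) gives (5).

**Step 2: the singular weight.** On $U_j$ put

$$v_j(\zeta)=\log\frac{|\zeta-\theta_j|^2}{r_j^2}+1-\frac{|\zeta-\theta_j|^2}{r_j^2},$$

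and put $v_j=0$ elsewhere. Then $v_j\le0$, $v_j$ is $C^1$ across $\partial U_j$, and

$$\Delta v_j=4\pi\delta_{\theta_j}-4r_j^{-2}\mathbf 1_{U_j}.$$

By (5), the function $\psi(\zeta)=\varphi(s)+\sum_jv_j(\zeta)$ satisfies $\Delta\psi\ge\varphi''(s)/2$. Also $\psi\le\varphi$, with equality outside the discs.

**Step 3: the interpolant.** Define the Lipschitz cutoff

$$\chi(\zeta)=\max_j\ \min\big\{1,\ (2-|\zeta-\theta_j|/r_j)_+\big\}.$$

It equals 1 on every $U_j$ and vanishes when $\theta\notin I$. At almost every point where $\nabla\chi\ne0$, we have $|\nabla\chi|=1/r_j$ for some $j$ with $|s|\le2r_j$. At such a point, (1) and (3) give

$$|\nabla\chi|^2\le\frac{3}{\ell r_j}\,\varphi''(s)\le\frac{\varphi''(s)}{16}.$$

Apply (2) with $a=\varphi''/2$ and $f=e^{it_0\zeta}\bar\partial\chi$. We have $|\bar\partial\chi|=|\nabla\chi|/2$, and $\psi=\varphi$ wherever $f\ne0$. Hence

$$\int|u|^2e^{-\varphi}\le\int|u|^2e^{-\psi}\le\frac18\int_I\int_{\mathbb R}e^{-2t_0s-\varphi(s)}\,ds\,d\theta=\frac18|I|A_{t_0}.$$

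The function $F=\chi e^{it_0\zeta}-u$ is holomorphic on the cylinder, and

$$\int|F|^2e^{-\varphi}\le(1+8^{-1/2})^2|I|A_{t_0}\le2|I|A_{t_0}. \tag{6}$$

On $U_j$, the function $u=e^{it_0\zeta}-F$ is holomorphic. Since $e^{-\psi}$ is not integrable near $\theta_j$, we must have $u(\theta_j)=0$. Thus $F(\theta_j)=e^{it_0\theta_j}$.

**Step 4: duality.** Expand $F(\zeta)=\sum_{t\in\mathbb Z}\gamma_te^{it\zeta}$. Parseval's identity and (6) give

$$2\pi\sum_t|\gamma_t|^2A_t\le2|I|A_{t_0}.$$

By Lemma 1, this forces $\gamma_t=0$ for $|t|>M$. The interpolation property now gives $x_{t_0}=\sum_{|t|\le M}\gamma_tx_t$. By Cauchy–Schwarz,

$$w_{t_0}|x_{t_0}|^2\le\frac{|I|}\pi\sum_{|t|\le M}w_t|x_t|^2 .$$

Together with (4), this proves Theorem D. ∎

## 3. Two probabilistic tools

The first tool is the noncommutative Khintchine inequality [19]. Let $G_t$ be fixed $d\times d$ matrices with $\|\sum G_tG_t^*\|\le v$ and $\|\sum G_t^*G_t\|\le v$. Let $z_t$ be i.i.d. $\mathcal{CN}(0,\sigma^2)$. For every integer $k\ge1$,

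$$\mathbb E\sum_js_j\Big(\sum_tz_tG_t\Big)^{2k}\le d\,(k\sigma^2v)^k. \tag{7}$$

By Markov's inequality, $\|\sum z_tG_t\|\le C\sigma\sqrt{v\log(d/\delta)}$ with probability at least $1-\delta$.

The second tool is a variant of results of Guédon, Mendelson, Pajor and Tomczak-Jaegermann [20] and of Liu [21]. We include a proof. Its covering step is a matrix form of the mistake-bound argument in [22].

**Lemma 2.** *Let $\mathcal V$ be a subspace of $\mathbb C^{d\times d}$. Let $\phi_1,\dots,\phi_n$ be independent random linear functionals on $\mathcal V$ with $|\phi_q(Z)|\le\|Z\|_*$. Put $Q(Z)=\sum_q|\phi_q(Z)|^2$ and $\Lambda=\log(2nd/\delta)$. With probability at least $1-\delta$,*

$$\mathbb EQ(Z)\le2Q(Z)+C\Lambda^4\|Z\|_*^2\qquad\text{for all }Z\in\mathcal V .$$

*Proof.* **Covering.** Fix the functionals and put $\|Z\|_\phi=\max_q|\phi_q(Z)|$. By Hahn–Banach, $\phi_q(Z)=\operatorname{tr}(G_q^*Z)$ with $\|G_q\|\le1$. Let $\mathcal A$ consist of the $4n$ Hermitian contractions

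$$\begin{pmatrix}0&\omega G_q\\ \bar\omega G_q^*&0\end{pmatrix},\qquad\omega\in\{\pm1,\pm i\}.$$

For $\|Z\|_*\le1$, the matrix

$$\tau_Z=\frac12\begin{pmatrix}(ZZ^*)^{1/2}&Z\\ Z^*&(Z^*Z)^{1/2}\end{pmatrix}+\frac{1-\|Z\|_*}{2d}I$$

is positive semidefinite with trace 1. Its inner products with the members of $\mathcal A$ are the numbers $\operatorname{Re}(\bar\omega\phi_q(Z))$.

Fix $0<\epsilon\le1$. Start from $S=0$ and write $\tau(S)=e^S/\operatorname{tr}e^S$. While some $A\in\mathcal A$ has $\operatorname{tr}A(\tau_Z-\tau(S))>2\epsilon$, replace $S$ by $S+\epsilon A$.

The potential $\log\operatorname{tr}e^S-\operatorname{tr}(\tau_ZS)$ is nonnegative and starts at $\log2d$. By the Golden–Thompson inequality and $e^{\epsilon A}\preceq(1+\epsilon^2)I+\epsilon A$, each step lowers it by at least $\epsilon^2$.

So, as $Z$ varies, there are at most $(4n+1)^{\epsilon^{-2}\log2d}$ possible final matrices $S$. Two matrices $Z$ with the same final $S$ are within $6\epsilon$ in $\|\cdot\|_\phi$. The nuclear unit ball therefore has metric entropy at most $C\Lambda^2/\epsilon^2$ at scale $\epsilon$.

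**Chaining.** For $\beta>0$, let

$$\mathcal F=\{Z\in\mathcal V:\|Z\|_*\le1,\ \mathbb EQ(Z)\le\beta\},\qquad Y=\sup_{\mathcal F}|Q-\mathbb EQ|.$$

Symmetrization with random signs $\varepsilon_q$ gives

$$\mathbb EY\le2\,\mathbb E\sup_{\mathcal F}\Big|\sum_q\varepsilon_q|\phi_q(Z)|^2\Big|.$$

Given the functionals, this process is subgaussian for the metric $2\sqrt{\beta+Y}\,\|Z-Z'\|_\phi$. Passing to a $1/n$-net in $\|\cdot\|_\phi$ changes its supremum by at most 2. Dudley's inequality on the net, followed by Jensen's inequality, gives

$$\mathbb EY\le C\Lambda^2\sqrt{\beta+\mathbb EY}+4 .$$

Hence $\mathbb EY\le\beta/4$ when $\beta=C'\Lambda^4$ with $C'$ large.

**Concentration.** The centred summands of $Q$ lie in $[-1,1]$, and on $\mathcal F$ their variances sum to at most $\beta$. Talagrand's inequality, in the form of Klein and Rio [23], states that

$$\mathbb P(Y\ge\mathbb EY+u)\le\exp\Big(-\frac{u^2}{2\beta+4\mathbb EY+3u}\Big).$$

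So $Y\le\beta/2$ with probability at least $1-e^{-\beta/60}\ge1-\delta$.

On this event, let $\|Z\|_*=1$. If $\mathbb EQ(Z)\le\beta$, the claim holds. Otherwise, scale $Z$ down until $\mathbb EQ=\beta$. The scaled matrix lies in $\mathcal F$, so $\mathbb EQ(Z)\le2Q(Z)$ by homogeneity. ∎

## 4. Proof of Theorem A

Indices $p,q$ range over $\{-M,\dots,M\}$. For scalar sequences $x$ and $\mathbb C^K$-valued sequences $E$ on $T$, define

$$W_t=\sum_{p+q=t}w_pw_q,\qquad\|x\|_W^2=\sum_tW_t|x_t|^2,\qquad\rho_p(E)^2=\sum_qw_pw_q|E_{p+q}|^2 .$$

Call $\{t:|t|\le\ell/2\}$ the *core*, and write $\|\cdot\|_{\rm core}$ for the Euclidean norm over it. Lemma 1 gives $W_t\le n$ for all $t$. For $t$ and $p$ in the core, it also gives

$$W_t\ge c\ell,\qquad\rho_p(E)\ge c\|E\|_{\rm core}. \tag{8}$$

For $v\in\mathbb C^K$, four-wise independence gives $\mathbb E_g|g^\top v|^2=|v|^2$ and $\mathbb E_g|g^\top v|^4\le3|v|^4$. By Hölder's inequality,

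$$|v|\le\sqrt3\;\mathbb E_g|g^\top v|. \tag{9}$$

The weight varies rapidly near the ends of the interval, so we apply Lemma 2 to each row separately, with a localized norm. Let $D_p$ be the diagonal matrix with entries $(1+|k-p|)^{-1/2}$ for $|k|\le M$. Put

$$\|E\|_{(p)}=\mathbb E_g\|D_pH(g^\top E)D_p\|_* .$$

**Lemma 3 (localization).** *For all $E,p,q$,*

$$\sqrt{w_pw_q}\,|E_{p+q}|\le\sqrt3\,\|E\|_{(p)},\qquad\sum_p\|E\|_{(p)}\le2(1+\log n)\|E\|_H .$$

*Proof.* The sum of the absolute entries on any antidiagonal of a matrix is at most its nuclear norm.

For scalar $x$, consider the entries $(k,k')$ of $D_pH(x)D_p$ with $k$ between $p$ and $q$ inclusive and $k'=p+q-k$. There are $1+|p-q|$ of them. Log-concavity gives $w_kw_{k'}\ge w_pw_q$. Each of the two diagonal factors is at least $(1+|p-q|)^{-1/2}$. Thus

$$\sqrt{w_pw_q}\,|x_{p+q}|\le\|D_pH(x)D_p\|_*.$$

Take $x=g^\top E$, average over $g$, and use (9). This proves the first inequality.

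For unit vectors $u,v$, Cauchy–Schwarz gives

$$\sum_p\|D_puv^*D_p\|_*=\sum_p|D_pu|\,|D_pv|\le\Big\|\sum_pD_p^2\Big\|\le2(1+\log n).$$

The second inequality follows from the singular value decomposition. ∎

**Proposition 4.** *Under the hypotheses of Theorem A, with probability at least $1-\delta$, the following hold for all $X\in\mathcal S_J$ and all $E$:*

$$\|X+E\|_H\ge\|X\|_H+\tfrac12\|E\|_H-C\sqrt{JL}\,\|\mathcal BE\|_W, \tag{10}$$

$$\|E\|_{\rm core}\le\frac{C\sqrt n}{\ell}\Big(\|\mathcal BE\|_W+\frac{\|E\|_H}{\sqrt{JL}}\Big). \tag{11}$$

*Proof.* For large $C_0$, the hypothesis forces $n\ge61$ and $K\le N$.

Fix $p$. The norm $\|E\|_{(p)}$ is the nuclear norm of an injective linear image of $E$, a matrix of order $n|\mathcal G|\le CN^3$. The functionals

$$\phi_q(E)=\sqrt{w_pw_q/(3\kappa)}\;b_{p+q}^*E_{p+q}$$

are independent. By Lemma 3, they have norm at most 1 with respect to $\|\cdot\|_{(p)}$. By (A), $\mathbb E\sum_q|\phi_q(E)|^2=\rho_p(E)^2/(3\kappa)$.

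Apply Lemma 2 with failure probability $\delta/n$, and take a union bound over $p$. With probability at least $1-\delta$, for all $p$ and $E$,

$$\rho_p(E)^2\le2\sum_qw_pw_q|(\mathcal BE)_{p+q}|^2+C\kappa L^4\|E\|_{(p)}^2 .$$

Take square roots and sum over $p$. Cauchy–Schwarz and Lemma 3 give

$$\sum_p\rho_p(E)\le\sqrt{2n}\,\|\mathcal BE\|_W+C\sqrt\kappa\,L^3\|E\|_H. \tag{12}$$

The rest of the proof is deterministic. Inequality (11) follows from (8), (12) and $\sqrt\kappa L^3\le\sqrt{N/(C_0JL)}$.

For (10), fix $X\in\mathcal S_J$. Let $P$ be the orthogonal projection onto the span of the vectors $a_j=(\sqrt{w_p}\,e^{i\theta_jp})_p$. Theorem D says that, for every coordinate vector $e_p$,

$$|Pe_p|^2\le\nu:=480J/\ell\le480JL/n .$$

Fix $g$ and put $A=H(g^\top X)$ and $Z=H(g^\top E)$. Then $A=\sum_j(g^\top h_j)a_ja_j^\top$, so $A=PAP^\top$.

Let $Z_0=(I-P)Z(I-P^\top)$. Its row and column spaces are orthogonal to those of $A$. Hence $\|A+Z_0\|_*=\|A\|_*+\|Z_0\|_*$. Since $Z$ is symmetric and $Z-Z_0=PZ+(I-P)ZP^\top$, we also have $\|Z-Z_0\|_*\le2\|PZ\|_*$. Therefore

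$$\|A+Z\|_*\ge\|A\|_*+\|Z\|_*-4\|PZ\|_* .$$

Writing $Z$ as the sum of its rows gives $\|PZ\|_*\le\sqrt\nu\sum_p|Z_{p,\cdot}|$. Moreover $\mathbb E_g|Z_{p,\cdot}|\le\rho_p(E)$. Averaging over $g$ yields

$$\|X+E\|_H\ge\|X\|_H+\|E\|_H-4\sqrt\nu\sum_p\rho_p(E).$$

Now insert (12). We have $\sqrt{\nu n}\le C\sqrt{JL}$. The loss in the coefficient of $\|E\|_H$ is at most $C\sqrt{\kappa JL^7/N}$, which is at most $1/2$ for large $C_0$. This proves (10). ∎

**Proof of Theorem A.** If $\mathcal BE=0$ and $E\ne0$, then (10) gives $\|X+E\|_H>\|X\|_H$. This proves part 1.

For part 2, put $E=\hat X-X$. Then $\|\mathcal BE\|_W\le2\sqrt n\,\eta$. Since $\|\hat X\|_H\le\|X\|_H$, inequality (10) gives $\|E\|_H\le C\sqrt{JL}\,\|\mathcal BE\|_W$. By (11),

$$\|E\|_{\rm core}\le C\eta\,n/\ell\le C\eta\log N. \qquad ∎$$

## 5. Proof of Theorem B

**One window.** First suppose $N\ge C_0\kappa JL^7$. Let

$$\hat X\in\arg\min_{X'}\ \tfrac12\|y-\mathcal BX'\|_W^2+\lambda\|X'\|_H,\qquad\lambda=C_1\sigma\sqrt{\kappa NL}. \tag{13}$$

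Since $w_p\le1$, the antidiagonal bound gives, for scalar $x$,

$$W_t|x_t|\le\sum_{p+q=t}\sqrt{w_pw_q}\,|x_t|\le\|H(x)\|_*.$$

By (9), the functional $E\mapsto W_tb_t^*E_t$ has norm at most $\sqrt{3\kappa}$ with respect to $\|\cdot\|_H$. By Hahn–Banach, it is represented by a matrix $G_t$ of order $n|\mathcal G|$ with $\|G_t\|\le\sqrt{3\kappa}$.

Condition on $(b_t)$ and apply (7) with $v=3\kappa N$. If $C_1$ is large, then with probability at least $1-\delta$,

$$\Big|\sum_tW_t\bar z_t\,b_t^*E_t\Big|\le\frac\lambda4\|E\|_H\qquad\text{for all }E. \tag{14}$$

Put $E=\hat X-X$ and compare the objective values of $\hat X$ and $X$. Inequalities (10) and (14) give

$$\tfrac12\|\mathcal BE\|_W^2+\tfrac\lambda4\|E\|_H\le C\lambda\sqrt{JL}\,\|\mathcal BE\|_W .$$

Hence $\|\mathcal BE\|_W^2\le C\sigma^2\kappa NJL^2$ and $\|E\|_H\le C\sqrt{JL}\,\|\mathcal BE\|_W$. Now use (8), (11) and $n/\ell\le L$. With probability at least $1-2\delta$, for all $X\in\mathcal S_J$,

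$$\|\mathcal BE\|_{\rm core}^2\le C\sigma^2\kappa JL^3,\qquad\|E\|_{\rm core}^2\le C\sigma^2\kappa JL^4. \tag{15}$$

**Covering the interval.** Now let $N$ be arbitrary. As in [12], we use windows that shrink towards the endpoints. Put $D=\lceil3^7C_0\kappa JL^7\rceil$ and $d(u)=2M-|u|$.

For $u\in T$ with $d(u)\ge D$, let $M_u=\lfloor d(u)/2\rfloor$ and take the window

$$u+\{-2M_u,\dots,2M_u\}\subset T.$$

Its length is at least $D$, and its core has radius at least $d(u)/(2L)$. Each dyadic range of $d(u)$ is therefore covered by $O(L)$ cores. In total, at most $\min(N,CL^2)$ cores cover $\{t:d(t)\ge D\}$.

The signal class and assumption (A) are preserved by translation and restriction. Solve (13) on each chosen window, using that window's own weight and the failure parameter $\delta/(4N)$. The logarithmic parameter of each window is at most $\log(4N^2/\delta)\le3L$. By the choice of $D$, each window meets the sample-size condition. So (15) holds on all chosen windows with probability at least $1-\delta/2$.

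If $d(t)\ge D$, take $\hat X_t$ from a window whose core contains $t$, and put $\hat x_t=b_t^*\hat X_t$. Summing (15), these indices contribute at most $C\sigma^2\kappa JL^5$ to the squared error of $\hat x$. They contribute at most $C\sigma^2\kappa JL^6$ to that of $\hat X$.

At most $2D$ indices remain, and for these we put $\hat x_t=y_t$. By the chi-square tail bound, they contribute at most $C\sigma^2(D+L)$ with probability at least $1-\delta/2$. This proves Theorem B. ∎

## 6. Proof of Theorem C

With complete data, a different weight removes every extra logarithm. Hankel matrices with power weights are classical in operator theory [24]. Our penalty is a spectral version of the sorted $\ell_1$ norm, and the analysis follows the pattern of [25].

By scaling, assume $\sigma=1$.

**The lift.** Let $m=\lfloor(N-1)/2\rfloor$, $a_p=(p+1)^{-1/4}$ and $\check x_t=x_{N-1-t}$. Define

$$\Gamma_0(x)=(a_pa_qx_{p+q})_{0\le p,q\le m},\qquad\Gamma x=\Gamma_0(x)\oplus\Gamma_0(\check x).$$

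The matrix $\Gamma x$ has order $d=2m+2\in\{N,N+1\}$. The estimator is

$$\hat x=\arg\min_x\ \tfrac12\|y-x\|_2^2+\|\Gamma x\|_\lambda,$$

where

$$\|A\|_\lambda=\sum_{j=1}^d\lambda_js_j(A),\qquad\lambda_j=6\sqrt{\log(ed/j)} .$$

The penalty is a nonnegative combination of Ky Fan norms, so it is convex and semidefinite representable. The lift has three properties.

*(i) If $x\in\mathcal X_J$, then $\operatorname{rank}\Gamma x\le2J$.* This is trivial if $J>m$. Otherwise, the $m+1-J$ shifts of the recurrence vector $\alpha$ are linearly independent and lie in the kernel of $(x_{p+q})_{p,q}$. The same argument applies to $\check x$.

*(ii) $\|\Gamma x\|_F^2\le2\pi\|x\|_2^2$.* Indeed, convexity of the integrand gives

$$\sum_{p+q=t}a_p^2a_q^2\le\int_0^{t+2}\frac{du}{\sqrt{u(t+2-u)}}=\pi .$$

*(iii) There are real symmetric matrices $G_t$ with disjoint supports such that*

$$\operatorname{tr}(G_t\,\Gamma x)=x_t,\qquad\|G_t\|_F\le1,\qquad\sum_tG_t^2\preceq3I .$$

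For $t\le m$, place the entries $1/((t+1)a_pa_q)$ on the antidiagonal $p+q=t$ of the first block. For $t>m$, do the same in the second block with $N-1-t\le m$ in place of $t$. The trace identity is immediate.

The square of a nonzero entry is $\sqrt{(p+1)(q+1)}/(p+q+1)^2$. This is at most $1/(p+q+1)$, so $\|G_t\|_F\le1$. The matrix $\sum_tG_t^2$ is diagonal, and its $p$th entry in either block is at most

$$\sqrt{p+1}\sum_{q\ge0}(p+q+1)^{-3/2}\le3 .$$

**The noise.** Put

$$Z=\sum_tz_tG_t,\qquad R=\Big(\sum_j(s_j(Z)-\lambda_j)_+^2\Big)^{1/2}.$$

By (iii) and Mirsky's inequality, the vector of singular values of $Z$ is a 1-Lipschitz function of $z$. Hence $R$ is 1-Lipschitz, and

$$\bar s_j=\Big(\frac1j\sum_{l\le j}s_l(Z)^2\Big)^{1/2}$$

is $j^{-1/2}$-Lipschitz. Apply (7) with $v=3$ and $k=\lceil\log(ed/j)\rceil$. This gives

$$\mathbb E\bar s_j\le(d/j)^{1/(2k)}\sqrt{3k}\le\sqrt{6e\log(ed/j)}\le\lambda_j-1 .$$

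Since $s_j(Z)\le\bar s_j$, Gaussian concentration gives, for $u\ge0$,

$$\mathbb P(s_j(Z)>\lambda_j+u)\le e^{-j(1+u)^2}\le e^{-j}e^{-u^2}.$$

Thus $\mathbb ER^2\le\sum_je^{-j}\le1$. By concentration again, with probability at least $1-\delta$,

$$R\le1+\sqrt{\log(1/\delta)}. \tag{16}$$

For every $e\in\mathbb C^N$, property (iii) and von Neumann's trace inequality give

$$\operatorname{Re}\langle z,e\rangle\le\sum_js_j(Z)\,s_j(\Gamma e)\le\|\Gamma e\|_\lambda+R\|\Gamma e\|_F. \tag{17}$$

**The oracle inequality.** Fix $J$ and $x\in\mathcal X_J$. Put $e=\hat x-x$, $A=\Gamma x$, $E=\Gamma e$, and

$$\Lambda_J^2=\sum_{j\le\min(4J,d)}\lambda_j^2\le CJ\log(eN/J).$$

By (i), $A$ has rank at most $2J$. Mirsky's inequality gives

$$\sum_{j\le2J}\lambda_j\big(s_j(A)-s_j(A+E)\big)\le\Lambda_J\|E\|_F.$$

Weyl's inequality gives $s_j(A+E)\ge s_{j+2J}(E)$, where terms with index above $d$ are zero. Since the $\lambda_j$ decrease,

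$$\|A\|_\lambda-\|A+E\|_\lambda\le\Lambda_J\|E\|_F-\sum_{j>4J}\lambda_js_j(E)\le2\Lambda_J\|E\|_F-\|E\|_\lambda. \tag{18}$$

The objective is 1-strongly convex, so its value at $x$ exceeds its minimum by at least $\frac12\|e\|_2^2$. Expand this inequality and apply (17), (18) and (ii):

$$\begin{aligned}
\|\hat x-x^\star\|_2^2-\|x-x^\star\|_2^2
&\le-\|e\|_2^2+2\operatorname{Re}\langle z,e\rangle+2\big(\|A\|_\lambda-\|A+E\|_\lambda\big)\\
&\le-\|e\|_2^2+2\sqrt{2\pi}\,(2\Lambda_J+R)\,\|e\|_2\\
&\le2\pi(2\Lambda_J+R)^2 .
\end{aligned}$$

The event (16) does not depend on $J$ or $x$. Minimizing over both proves Theorem C. ∎

## References

1. S. Li, M. B. Wakin, G. Tang. Atomic norm denoising for complex exponentials with unknown waveform modulations. arXiv:1902.05238.
2. D. Yang, G. Tang, M. B. Wakin. Super-resolution of complex exponentials from modulations with unknown waveforms. *IEEE Trans. Inf. Theory*, 2016.
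3. J. Chen, W. Gao, S. Mao, K. Wei. Vectorized Hankel lift: a convex approach for blind super-resolution of point sources. arXiv:2008.05092.
4. G. Tang, B. N. Bhaskar, P. Shah, B. Recht. Compressed sensing off the grid. *IEEE Trans. Inf. Theory*, 2013.
5. C. Poon, N. Keriven, G. Peyré. The geometry of off-the-grid compressed sensing. *Found. Comput. Math.*, 2023.
6. Y. Chen, Y. Chi. Robust spectral compressed sensing via structured matrix completion. arXiv:1304.8126.
7. J.-F. Cai, X. Qu, W. Xu, G.-B. Ye. Robust recovery of complex exponential signals from random Gaussian projections via low rank Hankel matrix reconstruction. arXiv:1503.02893.
8. X. Wu, J.-F. Cai, Z. Xu, Z. Yang. Lifted restricted isometry property and fast algorithm for spectral compressed sensing with near-rank-optimal sample complexity. arXiv:2610.18032.
9. J. Yi, S. Dasgupta, J.-F. Cai, M. Jacob, J. Gao, M. Cho, W. Xu. Separation-free super-resolution from compressed measurements is possible: an orthonormal atomic norm minimization approach. *Inf. Inference*, 2023.
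10. D. Cai, X. Chen, X. Shao, Y. Wang. Learning Fourier-sparse signals and multiband signals. arXiv:2609.02977.
11. G. Tang, B. N. Bhaskar, B. Recht. Near minimax line spectral estimation. arXiv:1303.4348.
12. D. M. Ostrovskii. Near-optimal and tractable estimation under shift-invariance. arXiv:2411.03383.
13. T. Erdélyi. Inequalities for exponential sums. arXiv:1602.02315.
14. D. S. Lubinsky. A survey of weighted approximation for exponential weights. arXiv:math/0701099.
15. A. Moitra. Super-resolution, extremal functions and the condition number of Vandermonde matrices. *STOC*, 2015.
16. N. Alon, L. Babai, A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. *J. Algorithms*, 1986.
17. L. Hörmander. $L^2$ estimates and existence theorems for the $\bar\partial$ operator. *Acta Math.* 113, 1965.
18. B. Berndtsson, J. Ortega-Cerdà. On interpolation and sampling in Hilbert spaces of analytic functions. *J. Reine Angew. Math.*, 1995.
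19. A. Buchholz. Operator Khintchine inequality in non-commutative probability. *Math. Ann.*, 2001.
20. O. Guédon, S. Mendelson, A. Pajor, N. Tomczak-Jaegermann. Majorizing measures and proportional subsets of bounded orthonormal systems. *Rev. Mat. Iberoam.*, 2008.
21. Y.-K. Liu. Universal low-rank matrix recovery from Pauli measurements. *NIPS*, 2011.
22. T. Zhang. Covering number bounds of certain regularized linear function classes. *J. Mach. Learn. Res.*, 2002.
23. T. Klein, E. Rio. Concentration around the mean for maxima of empirical processes. *Ann. Probab.*, 2005.
24. V. V. Peller. *Hankel Operators and Their Applications*. Springer, 2003.
25. P. C. Bellec, G. Lecué, A. B. Tsybakov. Slope meets Lasso: improved oracle bounds and optimality. *Ann. Statist.*, 2018.
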